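\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{times}

\title{Borel class of local problems on grids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\ufootnote#1{\let\savedthfn\thefootnote\let\thefootnote\relax
\footnote{#1}\let\thefootnote\savedthfn\addtocounter{footnote}{-1}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}[1]{{\bf\Sigma}^0_{#1}}
\newcommand{\bP}[1]{{\bf\Pi}^0_{#1}}
\newcommand{\bD}[1]{{\bf\Delta}^0_{#1}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\newenvironment{proof}{\noindent{\bf Proof.}\ }{\hfill$\square$\bigskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\maketitle

\ufootnote{{\it Mathematics Subject Classification.} Primary: 03E15, Secondary: 37B51, 54H05}
\ufootnote{{\it Keywords and phrases.} Borel class, locally checkable labeling, subshift of finite type, Baire category}

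\noindent{\bf Abstract.} We prove that, for each $d\geq 2$, the ordinals occurring as the least Borel class of a solution to a locally checkable labeling problem on $\Z^d$ are exactly the nonzero ordinals below $\delta^1_2$.

\section{Introduction}

Descriptive combinatorics, which goes back to [K-S-T], asks when a combinatorial problem on a Polish space has a Borel solution. When there is one, it is natural to look for its least possible Borel class. Lecomte and Zelen\'y showed that simple data give no bound on this class. For each countable ordinal $\xi$, they build in [L-Z2] a closed graph that has a Borel coloring with two colors and no $\bD\xi$-measurable coloring with finitely many (see also [L-Z1]). In these examples the problem is fixed and the complexity lies in the graph. We consider the opposite situation, where the graph is a grid and the problem is given by finitely many local rules.

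A {\bf local problem} on $\Z^d$, also called an LCL or a subshift of finite type, is a set $Y\subseteq A^{\Z^d}$, with $A$ finite, defined by forbidding finitely many finite patterns. If $\Z^d$ acts on $X$, a {\bf solution} of $Y$ on $X$ is a map $c:X\to A$ such that $v\mapsto c(v\cdot x)$ is in $Y$ for each $x\in X$. A {\bf free space} is a zero-dimensional Polish space with a free continuous action. The main example is the free part $F_d$ of the shift $(v\cdot x)(u):=x(u+v)$ on $2^{\Z^d}$. If $Y$ has a Borel solution on $F_d$, then the {\bf class} of $Y$ is the least $\xi\geq 1$ for which it has a $\bD\xi$-measurable one. Which ordinals are classes of local problems?

For $d=1$, the class is always $1$ (see [G-R1]). For $d\geq 2$, proper $3$-coloring has a Borel solution and no continuous one (see [G-J-K-S1] and [G-J-K-S2]), and we know of no earlier lower bound going beyond continuity. Greb\'\i k and Rozho\v n note in [G-R2] that all the Borel solvable problems known to them are solved by one method, the toast algorithms, and ask whether this is always the case. Other regularity notions on grids are separated in [B-B-L-W].

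The closest earlier work is [W]. There Weilacher proves that every finite class occurs on the non-abelian free groups, and asks where the hierarchy stops for these groups. His proof relies on Marks' determinacy lemma for free products, and he points out that its first step already fails on $\Z^2$. We solve the problem for grids. Recall that $\delta^1_2$ is the least ordinal which is not the order type of a (lightface) $\Delta^1_2$ well-ordering of a subset of $\omega$.

\bigskip
\noindent{\bf Theorem}\ {\it Let $d\geq 2$. An ordinal $\xi$ is the class of a local problem on $\Z^d$ if and only if $1\leq\xi<\delta^1_2$. If $3\leq\xi<\delta^1_2$, then the problem can be chosen to have a $\bD\xi$-measurable solution on every free space.}
\bigskip

In the notation of [W], the hierarchy $\mathtt{BAIRE}_\alpha(\Z^d)$ therefore gains new problems at every level $2\leq\alpha<\delta^1_2$. We will see that it gains none afterwards, and that the question about toast algorithms has a negative answer.

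The proof starts from the two ideas of [L-Z2]. Non-compactness allows a closed set to carry an arbitrary Borel rank, and M\'atrai's topologies detect this rank by Baire category. The second idea is essential here: a finite set of rules has to recognize a code for $\xi$, and ours can do so only on a comeager set. In Section 2 we use these ideas to build problems of each class on the tails of binary sequences. Such problems have an input, while local problems have none. Sections 3 and 4 provide the tools to remove the input without changing the class.

\section{M\'atrai sets and tail problems}

\noindent{\bf Notation.} If $(E_j)$ is a sequence of sets, then $E_{\geq k}:=\prod_{j\geq k}E_j$ and $E_{[k,N)}:=\prod_{k\leq j<N}E_j$. We write $2_{\geq k}$ for $2^{[k,\omega)}$, and $z_{\geq k}$, $z_{>k}$ for the tails of a sequence $z$. Borel classes always refer to the usual topologies. We use freely the Kuratowski-Ulam theorem, the topological zero-one law, the fact that category quantifiers preserve Borelness, and the Galvin-Prikry theorem (8.41, 8.46, 16.1 and 19.11 in [K]).

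\medskip
The following result is due to M\'atrai [M]. In this form it is part of Lemma 2.2 in [L-Z2].

\begin{lem}\label{matrai}
Let $1\leq\eta<\omega_1$. There are a nonempty $\bP\eta$ set $P_\eta\subseteq\omega^\omega$ and a Polish topology $\tau_\eta$, finer than the usual one, such that $P_\eta$ is $\tau_\eta$-closed and $\tau_\eta$-nowhere dense, and every $\bS\eta$ set which is $\tau_\eta$-nonmeager in $P_\eta$ is $\tau_\eta$-nonmeager in $\omega^\omega$.
\end{lem}

\begin{lem}\label{closed}
Let $2\leq\xi<\delta^1_2$. There is a $\bS\xi$-measurable map $W=(W_i)_{i\in\omega}:2^\omega\to\omega^\omega$ whose graph is the body of a $\Delta^1_2$ tree, and such that for each $1\leq\eta<\xi$ there are $i$ and a continuous $\varphi:\omega^\omega\to 2^\omega$ with $P_\eta=\{\alpha\mid W_i(\varphi(\alpha))=0\}$.
\end{lem}

\begin{proof}
Let $\prec$ be a $\Delta^1_2$ well-ordering of type $\xi$. A node is a natural number coding a nonempty sequence $(a_0,n_0),\dots,(a_l,n_l)$ with $a_0\succ\dots\succ a_l$ and $n_j\in\omega$. Its rank is the $\prec$-rank of $a_l$, and its children are its extensions by one term. We set $W_u:=0$ if $u$ is not a node, and $W_u(x):=x(u)$ if $u$ has rank $0$. Otherwise $W_u(x):=v+1$, where $v$ is the least child of $u$ with $W_v(x)=0$, and $W_u(x):=0$ if there is no such child. These equations are closed conditions on $(x,w)\in 2^\omega\times\omega^\omega$, and they determine $w$. So the graph of $W$ is the body of a tree arithmetical in $\prec$.

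Let us read $\bP0$ as ``clopen''. By induction, $\{W_u=0\}$ is $\bP\eta$ if $u$ has rank $\eta$, so $W$ is $\bS\xi$-measurable. If $\eta\geq 1$, any $\bP\eta$ subset of $\omega^\omega$ can be written $\bigcap_v\neg B_v$, where $v$ ranges over the children of $u$ and $B_v\in\bP{{\rm rank}(v)}$. Distinct children use disjoint sets of digits of $x$. By induction again, any $\bP\eta$ set is a continuous preimage of $\{W_u=0\}$.
\end{proof}

\begin{defi}
A {\bf tail problem} is a recursive sequence of nonempty finite sets $S_k$ and relations $R_k\subseteq S_k\times 2\times S_{k+1}$. A {\bf solution} is a sequence of maps $s_k:2_{\geq k}\to S_k$ such that $\big(s_k(z_{\geq k}),z_k,s_{k+1}(z_{>k})\big)\in R_k$ for all $z\in 2^\omega$ and $k\in\omega$. It is $\bD\xi$-measurable if each $s_k$ is.
\end{defi}

In the next proof, the solution itself has to supply a code for $W$. We test this code by domination, in the spirit of [T-V]. As in [W], unwanted values are penalized by an impossible $2$-coloring.

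\begin{lem}\label{tail}
Let $2\leq\xi<\delta^1_2$. There is a tail problem with a $\bD\xi$-measurable solution and no $\bD\eta$-measurable solution for $1\leq\eta<\xi$.
\end{lem}

\begin{proof}
Let $W$ be given by Lemma \ref{closed}. By $\Pi^1_1$ uniformization (see 4E in [Mo]), there is a $\Pi^1_1$ singleton $r^*\in 2^\omega$ whose even digits code a tree with body $\mbox{Gr}(W)$. Fix trees $T(r)$ on $\omega$, uniformly recursive in $r\in 2^\omega$, such that $T(r)$ is well-founded exactly when $r=r^*$. Say that $\sigma\in\omega^{<\omega}$ is {\it below} $g\subseteq\omega$ if $g$ has at least $|\sigma|$ elements and $\sigma(n)$ is at most the $n$-th of them, for each $n<|\sigma|$. Consider the following conditions on $(r,x,g,w)\in(2^\omega)^3\times\omega^\omega$:

\smallskip
(i) all the initial segments of $\big(x,(w_{i+1})_{i\in\omega}\big)$ are in the set coded by the even digits of $r$,

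(ii) no $\sigma\in T(r)$ of length $w_0$ is below $g$.
\smallskip

\noindent They define a $\Pi^0_1$ set, which is the body of a recursive tree $V$.

\head{The problem.}
Using a recursive bijection between the index sets, we view $z\in 2^\omega$ as a tuple $(p,m,g,e)\in 2^\omega\times 2^{2^{<\omega}}\times 2^\omega\times 2^\omega$, and we set $x(z)(k):=m(p|k)$. We look for a map $f=(r,w,\varepsilon):2^\omega\to 2^\omega\times(\omega+1)^\omega\times 2^\omega$ such that

\smallskip
(1) $r(z)=r(z')$ if $z$ and $z'$ differ in exactly one digit,

(2) $\varepsilon_i(z)\neq\varepsilon_i(z')$ if $z$ and $z'$ differ exactly in the digit $e_l$, and $w_i(z),w_i(z')>l$,

(3) $\big(r(z),x(z),g,w(z)\big)|n\in V$ if $w(z)|n\in\omega^n$.
\smallskip

This is a tail problem. Indeed, code $n\in\omega+1$ by the characteristic function of $\{l\mid l<n\}$, so that $f$ takes values in $2^\omega$. A violation of (1)-(3), or of this coding convention, is witnessed recursively by finitely many digits of $z$, $f(z)$ and $f(z')$, where $z'$ differs from $z$ in one digit. Let $S_k$ be the set of all maps $s:2^k\to 2^k$. Put $(s,a,s')\in R_k$ if the table $s$ witnesses no violation and $s(u)\subseteq s'(ua)$ for all $u\in 2^k$. The formula $s_k(z_{\geq k})(z|k)=f(z)|k$ matches the solutions with the maps $f$ satisfying (1)-(3). A solution is $\bD\eta$-measurable exactly when the corresponding $f$ is $\bS\eta$-measurable.

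\head{The upper bound.}
We set $r:=r^*$ and $w_{i+1}:=W_i(x(z))$. Let $w_0$ be the least number satisfying (ii). It exists by K\"onig's lemma, and it is $\bD2$-measurable since (ii) is a closed condition on $g$. Finally, let $\varepsilon_i:=\sum_{l<w_i}e_l\bmod 2$. This map is $\bS\xi$-measurable and satisfies (1)-(3).

\head{The lower bound.}
Suppose that $f$ satisfies (1)-(3) and is $\bS\eta$-measurable, with $\eta<\xi$. For fixed $p,m,g,i$, the set $\{e\mid w_i=\omega\}$ is meager. Otherwise a set $\{e\mid w_i=\omega\wedge\varepsilon_i=j\}$ would be comeager in a cylinder. It would then contain two points differing in one digit, contrary to (2).

Let $i$ and $\varphi$ be given for $\eta$ by Lemma \ref{closed}. Let $\tau'$ be the sum of the restrictions of $\tau_\eta$ to $P_\eta$ and to its complement. This is a Polish topology. Let $G$ be the group of finitely supported elements of $(\Z/2\Z)^\omega$. We view finite binary words as elements of $G$, and set
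$$E:=2^\omega\times(\omega^\omega,\tau')^G\times 2^\omega .$$
The group $G^2$ acts on $E$ by the homeomorphisms
$$(\gamma,\gamma')\cdot\big(p,(\alpha_\delta)_{\delta\in G},e\big):=\big(p+\gamma,(\alpha_{\delta+\gamma})_{\delta\in G},e+\gamma'\big).$$
This action is topologically transitive, because $\gamma$ can be chosen with prescribed first digits and outside a given finite set.

For $t=(p,(\alpha_\delta),e)\in E$ and $g\subseteq\omega$, let $z(t,g):=(p,m,g,e)$, where $m(u):=\varphi(\alpha_{u+p|k})(k)$ for $u\in 2^k$. This map is continuous for the usual topologies, and $x(z(t,g))=\varphi(\alpha_0)$. The action of $(\gamma,\gamma')$ does not change $m(u)$ when $|u|$ is beyond the support of $\gamma$, so it changes only finitely many digits of $z(t,g)$. By (1) and the zero-one law, $r(z(t,g))$ takes one value $\bar r(g)$ for comeager many $t$. By the Kuratowski-Ulam theorem, $w(z(t,g))\in\omega^\omega$ for comeager many $t$, and then (i) and (ii) hold by (3).

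The map $\bar r$ is Borel and invariant under finite changes. We apply the Galvin-Prikry theorem to its digits one after another, and diagonalize. This gives an infinite $H\subseteq\omega$ such that $\bar r$ has a constant value $r'$ on the infinite subsets of $H$. If $T(r')$ had an infinite branch, then all its initial segments would be below a sparse enough infinite $g\subseteq H$, contrary to (ii). Thus $r'=r^*$.

Fix an infinite $g\subseteq H$. By (i), $w_{i+1}(z(t,g))=W_i(\varphi(\alpha_0))$ for comeager many $t$. We can therefore fix all the coordinates of $t$ other than $\alpha_0$ so that this holds for $\tau'$-comeager many $\alpha_0$. The set $S:=\{\alpha_0\mid w_{i+1}(z(t,g))=0\}$ is $\bS\eta$, and it differs from $P_\eta$ by a $\tau'$-meager set. So $S$ is $\tau_\eta$-comeager in $P_\eta$ and $\tau_\eta$-meager in $\omega^\omega$, which contradicts Lemma \ref{matrai}.
\end{proof}

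\section{Products of finite sets}

A Borel map with finitely many values on a product of fast growing finite sets is constant on a large subproduct (see [D-L-T], and [S-Z] for submeasures). We need a version with a parameter $z\in 2^\omega$, in which the constant value keeps the Borel class of the map and depends on the same tail of $z$.

Let $Q_j$ be nonempty finite sets, and $c_j$ be natural numbers. Let $\nu_j$ be a submeasure on $Q_j$, that is, a monotone subadditive real function on its subsets with $\nu_j(\emptyset)=0$. We write $\|H\|:=\log_2\nu_j(H)$ for $H\subseteq Q_j$, and set $\Omega_j:=2\times Q_j$,
$$a_j:=|\Omega_{[0,j)}|,\qquad e_j:=\sum_{k\leq j}(c_k+a_k),\qquad C_j:=2a_je_j,\qquad m_j:=2^{C_j^{e_j+1}}.$$
Note that $m_j$ depends only on $Q_0,\dots,Q_{j-1}$ and $c_0,\dots,c_j$.

\begin{lem}\label{open}
Let $O\subseteq Q_{\geq k}$ be open, and let $H_j\subseteq Q_j$ have positive submeasure for $j\geq k$. Then there are $K_j\subseteq H_j$ with $\|K_j\|\geq\|H_j\|-a_j$ such that $K_{\geq k}$ is contained in $O$ or disjoint from $O$.
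\end{lem}

\begin{proof}
Let $O^N$ be the union of the cylinders over $[k,N)$ contained in $O$. We first treat $O^N$. We keep $H_j$ for $j\geq N$, and shrink the other sets for $j=N-1,\dots,k$ in turn. When we reach $j$, membership in $O^N$ depends only on the coordinates up to $j$, provided that the later ones are in the sets already chosen. Each element of $H_j$ thus defines a subset of $Q_{[k,j)}$. This splits $H_j$ into at most $2^{a_j}$ classes, and we keep one of largest submeasure.

If for some $N$ the resulting product is contained in $O^N$, we are done. Otherwise the $N$-th product is disjoint from $O^N$ for each $N$. Along a subsequence each factor is eventually constant, and the limit product is disjoint from every $O^N$.
\end{proof}

\begin{lem}\label{canon}
Assume that $\nu_j(Q_j)>m_j$ for each $j$. Let $1\leq\xi<\omega_1$, and let $g_k:\Omega_{\geq k}\to V_k$ be $\bD\xi$-measurable maps, with $|V_k|\leq c_k$. Then there are $\bD\xi$-measurable maps $g^*_k:2_{\geq k}\to V_k$ with the following property. For each $z\in 2^\omega$ there are $K_j\subseteq Q_j$ with $\nu_j(K_j)>1$ such that
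$$g_k\big((z,q)_{\geq k}\big)=g^*_k(z_{\geq k})\quad\mbox{ for all }k\in\omega\mbox{ and }q\in K_{\geq 0}.$$
\end{lem}

\begin{proof}
For each $k$ and $v\in V_k$, we describe $g_k^{-1}(\{v\})$ by a countable well-founded tree. Each node has a rank and carries a subset of $\Omega_{\geq k}$. The root has rank $\xi$ and carries $g_k^{-1}(\{v\})$. A node of rank $0$ is a leaf and carries a clopen set. Any other node carries the union of the complements of the sets carried by its children, which have smaller ranks.

We give the root the level $k$. The remaining nodes of all the trees get pairwise distinct levels in $\omega$, each larger than that of its parent. We choose the level of a node of rank $0$ so large that its set depends only on the coordinates below this level. An {\it index} $i$ consists of a node, of level $k_i$ and rank $\eta_i$, together with an element of $\Omega_{[k,k_i)}$, where $k$ is the level of its root. Let $B_i\subseteq\Omega_{\geq k_i}$ be the corresponding section of the set carried by the node. There are at most $e_j$ indices of level at most $j$. If $\eta_i=0$, then $B_i$ is empty or full. Otherwise
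$$B_i=\bigcup_{(t,i')\in E_i}\{t\}\times(\Omega_{\geq k_{i'}}\setminus B_{i'}),$$
where $E_i$ is a set of pairs with $\eta_{i'}<\eta_i$ and $t\in\Omega_{[k_i,k_{i'})}$. We set $b_j(\eta):=C_j^{\rho+1}$, where $\rho$ is the number of indices of level at most $j$ and rank greater than $\eta$.

\head{The construction.}
We define $B^*_i\subseteq 2_{\geq k_i}$ at stage $\eta_i$. If $\eta_i=0$, then $B_i^*$ is empty or full, as $B_i$ is. We also maintain sets $H_j(y)\subseteq Q_j$, for $y\in 2_{\geq j}$. They are equal to $Q_j$ at stage $0$, they only decrease, and we take intersections at limit times.

Let $1\leq\eta\leq\xi$. For $i$ of rank $\eta$, $y\in 2_{\geq k_i}$ and $N>k_i$, let $O^N_{i,y}$ be the set of $q\in Q_{\geq k_i}$ such that, for some $(t,i')\in E_i$ with $k_{i'}\leq N$, the sequence $(y,q)$ extends $t$ and $y_{\geq k_{i'}}\notin B^*_{i'}$. Membership in this set depends only on the coordinates below $N$. We put $O_{i,y}:=\bigcup_N O^N_{i,y}$.

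Stage $\eta$ has $\omega$ steps. Each triple $(i,N,u)$, with $\eta_i=\eta$, $N>k_i$ and $u\in 2^{[k_i,N)}$, is treated at infinitely many of them. At such a step we consider all the $y\in 2_{\geq k_i}$ which extend $u$ and are not yet in $B^*_i$. We ask whether there are $K_j\subseteq H_j(y_{\geq j})$, for $k_i\leq j<N$, with
$$\|K_j\|\geq\|H_j(y_{\geq j})\|-b_j(\eta)\quad\mbox{ and }\quad K_{[k_i,N)}\times Q_{\geq N}\subseteq O^N_{i,y}.$$
If so, we take the first such tuple in a fixed order, replace $H_j(y_{\geq j})$ with $K_j$, and put $y$ into $B^*_i$. There is no conflict, since distinct $y$ extending $u$ have distinct tails $y_{\geq N}$.

We check by induction that $B_i^*$ is $\bS\eta$, and that each $H_j$ is $\bD{\eta+1}$-measurable at the end of stage $\eta$. Only finitely many stages modify $H_j$, so it is $\bD\eta$-measurable at the beginning of stage $\eta$, even if $\eta$ is a limit. The maps $y\mapsto O^N_{i,y}$ are also $\bD\eta$-measurable. Hence each step is $\bD\eta$-measurable. It follows that $B_i^*$ and the sets $\{y\mid q\notin H_j(y)\}$, for $q\in Q_j$, are $\bS\eta$ at the end of the stage, as required.

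A given set $H_j(y)$ is modified at most once for each pair $(i,y')$ with $k_i\leq j$ and $y'_{\geq j}=y$. There are at most $2^je_j\leq C_j/2$ such pairs. If $k_i\leq j$ and $\eta_i>\eta$, then $b_j(\eta_i)\leq b_j(\eta)/C_j$. Thus $\|H_j(y)\|$ decreases by at most $b_j(\eta)/2$ in total after the end of stage $\eta$.

\head{The verification.}
Fix $z$, and start from the final sets $H_j(z_{\geq j})$. We list the indices of positive rank in a sequence, and apply Lemma \ref{open} successively to the sets $O_{i,z_{\geq k_i}}$. The $j$-th set is shrunk at most $e_j$ times, with a total loss of at most $a_je_j=C_j/2$. Let $K_j$ be the result. If $H_j^\eta$ is the value of $H_j(z_{\geq j})$ at the end of stage $\eta$, then
$$K_j\subseteq H_j^\eta\quad\mbox{ and }\quad\|K_j\|\geq\|H^\eta_j\|-b_j(\eta).\eqno(*)$$
For $\eta=0$, this gives $\nu_j(K_j)>1$.

We claim that $(z,q)_{\geq k_i}\in B_i\Leftrightarrow z_{\geq k_i}\in B_i^*$ for each $q\in K_{\geq 0}$. We argue by induction on $\eta:=\eta_i$, the case $\eta=0$ being clear. Put $k:=k_i$ and $y:=z_{\geq k}$. By the induction hypothesis, the left-hand side means that $q_{\geq k}\in O_{i,y}$. If $y\in B_i^*$, this holds by construction. Conversely, if it holds, then $K_{\geq k}\subseteq O_{i,y}$. By compactness there is $N$ with $K_{[k,N)}\times Q_{\geq N}\subseteq O^N_{i,y}$. From some step of stage $\eta$ on, $H_j(z_{\geq j})=H_j^\eta$ for all $j<N$. By $(*)$, $y$ is in $B_i^*$ after the next step treating $(i,N,y|[k,N))$. This proves the claim.

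By the claim, the $\bS\xi$ sets $B_i^*$ attached to the roots of level $k$ form a partition of $2_{\geq k}$ indexed by $V_k$. This partition defines $g_k^*$.
\end{proof}

\section{Rigid and distorted tilings}

Let $\Z_2$ be the ring of $2$-adic integers. If $t\in\Z_2$ and $\ell$ is a power of $2$, then $\lfloor t/\ell\rfloor:=(t-(t\bmod\ell))/\ell$. We set $t[n]:=\lfloor t/(2\cdot 4^n)\rfloor$.

The first lemma is a variant of Robinson's tiling [R], with data on the columns as in [A-S] and [D-R-S]. We give a proof because we need property (d).

\begin{lem}\label{rigid}
Let ${\cal R}_n\subseteq 2^{2^n}\times 4\times 2^{2^{n+1}}$ be relations whose union is decidable in linear space. Then there are a local problem $Y$ on $\Z^2$ and continuous maps $\theta:Y\to\Z_2$, $\sigma_n:Y\to 2^{2^n}$ such that

\smallskip
(a) $\theta((i,j)\cdot y)=\theta(y)+i$,

(b) $\sigma_n(v\cdot y)=\sigma_n(y)$ if $\theta(v\cdot y)[n]=\theta(y)[n]$,

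(c) $\big(\sigma_n(y),\theta(y)[n]\bmod 4,\sigma_{n+1}(y)\big)\in{\cal R}_n$,

(d) if there are $\bD\xi$-measurable maps $f_n:\Z_2\to 2^{2^n}$ with $\big(f_n(4t+a),a,f_{n+1}(t)\big)\in{\cal R}_n$ for all $n$, $t$ and $a<4$, then $Y$ has a $\bD\xi$-measurable solution on $(\Z_2\setminus\Z)^2$, where $\Z^2$ acts by translation.
\end{lem}

\begin{proof}
We describe $Y$ in three layers. A rule checked by a finite automaton along the rows or the columns is made local by writing the states in the cells. In particular, a counter modulo $4$ expresses that the cells of some kind in a row follow a given cycle of length $4$.

\head{Levels.}
The columns are alternately low and high, and so are the rows. Each column carries a bit $\alpha$, each row a bit $\beta$, and each cell a number $\delta\in\{-2,\dots,2\}$. We impose the following rules on the rows, and the same rules on the columns with $(-\delta,\beta)$ in place of $(\delta,\alpha)$.

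\smallskip
(R0) In a low row, $\delta=0$ in the low columns and $\delta>0$ in the high ones.

(R1) The cells with $\delta\geq 0$ follow the cycle $(\delta=0,\alpha=0)$, $(\delta=1)$, $(\delta=0,\alpha=1)$, $(\delta=2)$.

(R2) In a high row, the cells with $\delta\geq-1$ follow the cycle $(\delta=-1,\alpha=0)$, $(\delta=0)$, $(\delta=-1,\alpha=1)$, $(\delta\geq 1)$.
\smallskip

Given a configuration, we define decreasing cosets $I_n$ of $2^n\Z$, and say that the columns in $I_n\setminus I_{n+1}$ have level $n$. We do the same for the rows. The expected value of $\delta$, in a column of level $a$ and a row of level $b$, is $a-b$ truncated to $[-2,2]$. Assume that the levels up to $n$ are defined, that $\delta$ is as expected when $\min(a,b)<n$, and that it has the expected sign when $\min(a,b)=n$. For $n=0$ this is (R0), level $0$ meaning low.

By (R1) in a row of level $n$, $\alpha$ alternates along the columns of level $n$. Exactly one column of $I_{n+1}$ lies between two consecutive ones. We give it level $n+1$ if the left one has $\alpha=0$. By (R1) and symmetry, $\delta$ is now as expected when $\min(a,b)=n$. So a row of level $n+1$ has $\delta=-1$ in the columns of level $n$, and $\delta=-2$ in those of smaller level. Rule (R2) then forces $\delta=0$ in the columns of level $n+1$, and $\delta\geq 1$ in $I_{n+2}$. By symmetry, the induction continues.

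We define $\theta$ by $I_n=\{i\mid\theta+i\in 2^n\Z_2\}$. It is continuous and satisfies (a). We call the cells with $\delta=0$ {\it crosses}. In a row of level $n$, they are exactly in the columns of level $n$, and conversely.

\head{Blocks.}
Some columns are flagged, including all the low ones. In each row, the flagged crosses are numbered cyclically $0,1,2,3$, and those with number $0$ are called {\it starts}. We require that starts have $\alpha=0$, and that a cell with $\delta=1$ be flagged exactly when the preceding cross is a start.

By induction, there are decreasing cosets $B_n\subseteq I_{n+1}$ of $2\cdot 4^n\Z$ such that the flagged columns of level $n$ form $B_n+2^n$, and the starts in any row of level $n$ form $B_{n+1}+2^n$. The sets $B_n$ and $I_{2n+1}$ are cosets of the same group and both contain $B_{2n}$, so they are equal. An {\it $n$-block} is a maximal interval on which $(\theta+i)[n]$ is constant. It begins at a point of $B_n$ and contains $2^n$ columns of level $n$.

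\head{Computations.}
Each column carries a data bit. The word of an $n$-block is read on its columns of level $n$, and $\sigma_n$ is the word of the $n$-block containing $0$. This gives (b). In each row, the data bit of a cell with $\delta=1$ is copied to the two neighboring crosses. A {\it tape} consists of the crosses of a row from one start up to, and excluding, the next one. In a row of level $n$, a tape has $l=2^{n+2}$ crosses. It holds the word of an $(n+1)$-block, with each letter doubled, and the words of its four $n$-blocks.

Fix a deterministic Turing machine which never leaves the tape, and accepts exactly when the four corresponding triples are in ${\cal R}_n$. For a suitable power $b$ of $2$, it halts in fewer than $b^l$ steps. Each cross carries a digit in base $b$ and one symbol of a configuration of the machine. We require that the number written on a tape increase by $1$ modulo $b^l$ from one row of level $n$ to the next. If this number is $0$, the configuration must be the initial one. Otherwise it must be the successor of the previous one, halting configurations being repeated. The rejecting state is forbidden. With carries and zero tests written in the crosses, these are rules between neighboring crosses, independent of $n$. They become local when the other cells pass the information along the rows and the columns. Every computation is run to its end, so (c) holds.

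\medskip
For (d), let $(\theta,\theta')\in(\Z_2\setminus\Z)^2$. The level $n$ of column $i$ is the $2$-adic valuation of $\theta+i$, which is finite, and $\alpha$ is the digit of $2^{n+1}$ in $\theta+i$. The rows are treated in the same way with $\theta'$. We give $\delta$ and the flags the values found above. The $n$-block containing $i$ gets the word $f_n((\theta+i)[n])$. The tapes of a row $j$ of level $n$ get the number $\lfloor(\theta'+j)/2^{n+1}\rfloor\bmod b^l$. These choices determine the computations and the auxiliary states, and all the rules are satisfied. The resulting map into $Y$ is equivariant. On a neighborhood of any given point, the label of the origin is a fixed function of finitely many values $f_n((\theta+i)[n])$. So it is $\bD\xi$-measurable.
\end{proof}

The problem $Y$ is too rigid to have a Borel solution on $F_2$, so we let its columns and rows bend. A similar operation on subshifts appears in [Ga-S], and Lemma \ref{phase} is close to the Borel version of Katok's theorem in [Sl].

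\begin{defi}
A {\bf clock} is a map $h:\Z\to\Z$ with $h(i+1)-h(i)\in\{0,1\}$ and $h(i+2)>h(i)$ for each $i$. A {\bf height function} is a map $h:\Z^2\to\Z$ such that each $h(\cdot,j)$ is a clock and $|h(i,j+1)-h(i,j)|\leq 1$.
\end{defi}

If $Y$ is a local problem on $\Z^2$, let $D(Y)$ be the set of the configurations
$$(i,j)\mapsto\big(h(i+1,j)-h(i,j),\ h(i,j+1)-h(i,j),\ y(h(i,j),j)\big),$$
where $h$ is a height function and $y\in Y$. This is a local problem. Indeed, the increments come from a height function when they sum to zero around each unit square and no two consecutive horizontal ones vanish. The last coordinate comes from a configuration $y$ when it is unchanged across each vanishing horizontal increment. Finally, each pattern of $y$ is visible in a window of proportional size.

We define $D'(Y)$ in the same way with the two axes exchanged, and set $Y^*:=D(D'(Y))$. Normalizing both height functions to vanish at the origin, we get a continuous map $\pi:Y^*\to Y$. For each $y\in Y^*$ there are a clock $h$ and integers $j_i$ such that
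$$\pi\big((i,0)\cdot y\big)=(h(i),j_i)\cdot\pi(y)\quad\mbox{ for each }i\in\Z.\eqno(**)$$

\begin{lem}\label{phase}
Any free $\Z^2$-space $X$ is a finite union of invariant $G_\delta$ sets, on each of which there is a continuous map $\theta$ into $\Z_2\setminus\Z$ such that $h_x:v\mapsto\theta(v\cdot x)-\theta(x)$ is a height function for every $x$.
\end{lem}

\begin{proof}
Let $\rho$ be the sup distance on the orbits. We set $r_0:=16$, $r_{n+1}:=2^{n+5}r_n$ and $\epsilon_n:=2^{n+2}/r_n$, so that $\epsilon_0=1/4$ and $\epsilon_{n+1}=1/(4r_n)$. For each $n$, partition $X$ into countably many clopen sets in which distinct points are at distance more than $8r_n$. A greedy construction along this partition gives a clopen maximal set of points at mutual distances more than $r_n$. A ball of radius $8r_n$ contains at most $256$ of these points. So a second greedy construction splits them into clopen sets $M^c_n$, for $c<256$, in which distances exceed $8r_n$. The sets
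$$X_c:=\big\{x\mid\limsup_n\big(3r_n/2-\rho(x,M_n^c)\big)=\infty\big\}$$
are invariant and $G_\delta$. They cover $X$ by maximality.

Fix $c$ and an orbit in $X_c$. For $y$ in this orbit, let $\lambda_y((i,j)\cdot y):=3i/4$. A real function $g$ on the orbit is {\it $\epsilon$-flat} if $g-\lambda_y$ is $\epsilon$-Lipschitz, which does not depend on $y$. We set $\chi_{n,y}:=\max\big(0,\min(1,3-\rho(\cdot,y)/r_n)\big)$ and
$$\Gamma_ng:=g+\sum_{y\in M_n^c}\chi_{n,y}\cdot\big(\lambda_y+2^n\lfloor 2^{-n}g(y)\rfloor-g\big).$$

If $g$ is $\epsilon_{n+1}$-flat, then $\Gamma_ng$ is $\epsilon_n$-flat. To see this, consider two points at distance $1$. At most one $y$ contributes to the sum at these points. If one does, let $u:=g-\lambda_y-2^n\lfloor 2^{-n}g(y)\rfloor$. Then $|u|\leq 2^n+1$ within distance $3r_n$ of $y$. The variation of $\Gamma_ng-\lambda_y$ between our two points is that of $(1-\chi_{n,y})u$. It is at most $\epsilon_{n+1}+(2^n+1)/r_n\leq\epsilon_n$.

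Choose $x_0$ in the orbit, and put $G_N:=\Gamma_0\cdots\Gamma_N\lambda_{x_0}$. This function is $1/4$-flat, so $v\mapsto\lfloor G_N(v\cdot x)\rfloor$ is a height function. The operator $\Gamma_0\cdots\Gamma_{n-1}$ commutes with the addition of multiples of $2^n$. Its value at $x$ uses only the data within distance $\sum_{m<n}3r_m\leq r_n/2$ of $x$. Suppose that $y\in M_n^c$ and $\rho(x,y)\leq 3r_n/2$. Then $\chi_{n,y}=1$ within distance $r_n/2$ of $x$, so that
$$G_N(x)\equiv(\Gamma_0\cdots\Gamma_{n-1}\lambda_y)(x)\pmod{2^n}\quad\mbox{ for all }N\geq n.$$
The right-hand side does not depend on $N$ or $x_0$, and is determined by finitely many clopen conditions on $x$. As $x\in X_c$, this applies to infinitely many $n$. Thus $\lfloor G_N(x)\rfloor$ converges in $\Z_2$ to a limit $\theta(x)$, and $\theta$ is continuous on $X_c$. The increments of $\lfloor G_N\rfloor$ are bounded and converge in $\Z_2$, so they are eventually constant, and $h_x$ is a height function.

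It remains to avoid $\Z$. We cover $X_c$ by the invariant $G_\delta$ sets $\{\theta\notin\Z\}$ and $\{\theta+1/3\notin\Z\}$, and use $\theta+1/3$ on the second one.
\end{proof}

\begin{lem}\label{lift}
Let $\xi\geq 3$. If $Y$ has a $\bD\xi$-measurable solution on $(\Z_2\setminus\Z)^2$, then $Y^*$ has one on every free $\Z^2$-space.
\end{lem}

\begin{proof}
A finite cover by invariant $G_\delta$ sets is refined by a finite partition into invariant $\bD3$ sets. So it is always enough to find a solution on each member of such a cover. Let $(X,\theta)$ be one of the pieces given by Lemma \ref{phase}, and consider the clopen set $X':=\{x\in X\mid h_x(1,0)=1\}$. For $x\in X'$, let $(a,j)*x$ be the unique point $(i,j)\cdot x$ of $X'$ with $h_x(i,j)=a$. This makes $X'$ a free space, and $\theta((a,j)*x)=\theta(x)+a$.

Put $x':=x$ if $x\in X'$, and $x':=(1,0)\cdot x$ otherwise. Then $((i,j)\cdot x)'=(h_x(i,j),j)*x'$. So any solution $c$ of $D'(Y)$ on $X'$ gives the solution $x\mapsto(h_x(1,0),h_x(0,1),c(x'))$ of $Y^*$ on $X$.

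We repeat this argument in $X'$, with the axes exchanged. It is then enough to solve $Y$ on finitely many free spaces $(X'',\star)$ with $X''\subseteq X'$. Each has a continuous map $\theta'$ into $\Z_2\setminus\Z$ with $\theta'((a,b)\star x)=\theta'(x)+b$. Moreover $(a,b)\star x=(a,j)*x$ for some $j$. Thus $(\theta,\theta'):X''\to(\Z_2\setminus\Z)^2$ is continuous and equivariant, and we compose it with the given solution.
\end{proof}

The last lemma says that a bit can be shown to several clocks at once.

\begin{lem}\label{bit}
From $m\geq 1$ one can compute $r\geq 1$ and a $4^r$-periodic map $\mu:\Z\to 2$ with the following property. For any clocks $h_1,\dots,h_m$ and any $a\in 2$, there is $i$ with $0\leq i<4^r-1$ and $\mu(h_t(i))=\mu(h_t(i+1))=a$ for all $t$.
\end{lem}

\begin{proof}
Let $\lambda_0:=4$. Given $\lambda_u$, let $\pi_u\geq(3m+2)\lambda_u$ be a power of $4$, $\lambda_{u+1}:=4\pi_u$, and $J_u:=[0,\lambda_u)+\pi_u\Z$. We show by induction on $u\leq m$ that any interval of $\lambda_u$ integers contains

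\smallskip
- two consecutive points at which $m$ given clocks are all outside $\bigcup_{v<u}J_v$,

- two consecutive points at which $u$ given clocks are all inside $\bigcup_{v<u}J_v$.
\smallskip

\noindent This is trivial for $u=0$. Let $I$ be an interval of length $\lambda_{u+1}$. Take $3m+1$ adjacent subintervals of length $\lambda_u$. On their union, a clock meets at most one of the intervals forming $J_u$, and does so at no more than $2\lambda_u$ consecutive points. These points meet at most three subintervals. So all the $m$ clocks avoid $J_u$ on one subinterval, and we apply the induction hypothesis there.

For the second assertion, $h_{u+1}[I]$ contains $2\pi_u$ consecutive integers. Hence $h_{u+1}$ maps some subinterval of length $\lambda_u$ into $J_u$, and we apply the induction hypothesis to the other $u$ clocks there.

It remains to take $4^r:=\lambda_m$, and for $\mu$ the characteristic function of $\bigcup_{v<m}J_v$.
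\end{proof}

\section{Proof of the main result}

The general construction gives the classes $\xi\geq 3$. We begin with a simple problem of class $2$.

\head{Example.}
We ask for a labeling by bits of the edges in the first two directions such that the sum around each unit square is odd. A continuous solution on $F_d$ would give one on every free space (see [Be], and Theorem 1.10 in [B-B-L-W]), in particular on the $d$-th power of the $3$-adic integers. That solution would be periodic, with a period $3^n$. Summing over the $9^n$ unit squares of a two-dimensional torus counts each edge twice and gives an odd number, which is absurd.

On the other hand, by [G-J] there is a continuous injection of $F_d$ into $2^\omega$ which maps points of the same orbit to eventually equal sequences. The weight of an edge is the least $n$ such that the images of its ends agree from $n$ on. It is $\bD2$-measurable, and the edges of weight at most $n$ form finite components. In each $\Z^2$-orbit, order the edges by weight, and break ties by a translation-invariant linear order. Keep an edge if no path of smaller edges joins its ends. This gives a spanning tree in each of these finite components, hence in the whole $\Z^2$-orbit. We label the edges of the tree by $0$, and any other edge by the parity of the area enclosed by the cycle that it closes in the tree. This is a solution, since the area modulo $2$ is additive on cycles. Each label is determined by finitely many weights, so the solution is $\bD2$-measurable.

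\bigskip
Here is the main lemma. We view $F_d$ as a $\Z^2$-space through the first two generators.

\bigskip
\noindent{\bf Lemma}\ {\it For each tail problem $(S_k,R_k)$ there is a local problem $Y^*$ on $\Z^2$ such that

\smallskip
(a) if $\xi\geq 3$ and the tail problem has a $\bD\xi$-measurable solution, then $Y^*$ has one on every free $\Z^2$-space,

(b) if $\xi\geq 1$, $d\geq 2$ and $Y^*$ has a $\bD\xi$-measurable solution on $F_d$, then the tail problem has one.}
\bigskip

\begin{proof}
We first define the parameters by recursion on $k$, starting with $L_0:=1$. Suppose that $L_k$ and $Q_0,\dots,Q_{k-1}$ are known. Let ${\cal H}_k$ be the finite set of the restrictions to $[0,L_k)$ of the clocks with $0\leq h(0)<L_k$. We set $V_k:=S_k\times{\cal H}_k$ and $c_k:=|V_k|$. This determines the number $m_k$ of Section 3, and Lemma \ref{bit} gives $r_k$ and $\mu_k$ for $m=m_k$. By periodicity, $\mu_k$ extends to $\Z_2$.

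Fix once and for all a machine which, on the input $(n_0,\dots,n_{k-1})$, computes these objects and prints $S_k$, $S_{k+1}$, $R_k$ and a full period of $\mu_k$. It also prints in unary $3(m_k+2)L_k$ and, if $k>0$, $n_{k-1}+r_{k-1}$. Let $n_k$ be its running time, which is at least the length of this output. We set
$$\ell_k:=2\cdot 4^{n_k},\quad L_{k+1}:=4^{r_k}\ell_k,\quad U_k:=3L_k\Z\cap[0,L_{k+1}-L_k],\quad Q_k:=U_k^2.$$

\head{The local problem.}
A state of height $n_0$ is a pair $(s,0)$ with $s\in S_0$, and $\kappa_{n_0}:=1$. If $n_k<n\leq n_{k+1}$, we set $\kappa_n:=4^{\max(0,n_k+r_k-n)}$, and a state of height $n$ is a pair $(s,u)$ with $s\in S_{k+1}$ and $u<\kappa_n$. Note that $\kappa_{n_k}=1$ for each $k$. There are at most $n^2$ states of height $n$, and we identify them, in order, with the first words of $2^{2^n}$. For $n<n_0$, ${\cal R}_n$ contains all the triples. For $n\geq n_0$, it consists of the triples $((s,u),a,(s',u'))$, with states of heights $n$ and $n+1$, such that

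\smallskip
- $(s,\mu_k(4u'+a),s')\in R_k$, if $n=n_k$,

- $s=s'$ and $u\equiv 4u'+a\pmod{\kappa_n}$, if $n$ is not of the form $n_k$.
\smallskip

\noindent By running our machine for at most $n$ steps on each successive input, we find all the $n_k\leq n$ and their tables in time polynomial in $n$. So $\bigcup_n{\cal R}_n$ is decidable in linear space. Lemma \ref{rigid} gives $Y$, and we take $Y^*=D(D'(Y))$.

\medskip
\noindent (a) Let $(s_k)$ be a $\bD\xi$-measurable solution. For $n\geq n_0$, let $k$ be least with $n\leq n_k$, and
$$f_n(t):=\Big(s_k\big((\mu_j(\lfloor t/4^{n_j-n}\rfloor))_{j\geq k}\big),\ t\bmod\kappa_n\Big).$$
For $n<n_0$, let $f_n$ be constant. These maps satisfy the hypothesis of Lemma \ref{rigid}(d), and Lemma \ref{lift} applies.

\medskip
\noindent (b) We write $i\cdot x$ for $(i,0)\cdot x$. Composing the given solution with $\pi$, we get a $\bS\xi$-measurable map from $F_d$ into $Y$. Let $\theta(x)$ be the value of $\theta$ at the image of $x$, and $\hat s_k(x)\in S_k$ be the first coordinate of the value of $\sigma_{n_k}$. By $(**)$ and Lemma \ref{rigid},

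\smallskip
(1) $i\mapsto\theta(i\cdot x)-\theta(x)$ is a clock,

(2) $\hat s_k(i\cdot x)=\hat s_k(x)$ if $\theta(i\cdot x)[n_k]=\theta(x)[n_k]$,

(3) $\big(\hat s_k(x),\mu_k(\theta(x)[n_k]),\hat s_{k+1}(x)\big)\in R_k$.
\smallskip

\noindent For (3), a downward induction from $n_{k+1}$ shows that $\sigma_n$ has the value $(\hat s_{k+1}(x),\theta(x)[n]\bmod\kappa_n)$ for $n_k<n\leq n_{k+1}$. By (1), we can define $\hat h_k(x)\in{\cal H}_k$ by
$$\hat h_k(x)(i):=(\theta(x)\bmod L_k)+\theta(i\cdot x)-\theta(x).$$

Say that $p\in U_k$ is {\it $a$-good} for $h\in{\cal H}_{k+1}$ if $\lfloor h/\ell_k\rfloor$ is constant on $[p,p+L_k)$ and $\mu_k$ maps its value to $a$. A pair $q=(q(0),q(1))\in Q_k$ is {\it good} for $h$ if $q(a)$ is $a$-good for $h$ for both $a\in 2$.

\head{Claim}{\it Any $m_k$ elements of ${\cal H}_{k+1}$ have a common good pair.}
\medskip

Extend them to clocks $h_t$, and fix $a$. The maps $i\mapsto\lfloor h_t(\ell_ki)/\ell_k\rfloor$ are clocks too, so Lemma \ref{bit} gives an integer $i$ for them. On the interval $[\ell_ki,\ell_k(i+1)]\subseteq[0,L_{k+1})$, each $\lfloor h_t/\ell_k\rfloor$ changes at most once, and $\mu_k$ maps its values to $a$. As $\ell_k\geq 3(m_k+2)L_k$, this interval contains $m_k+1$ disjoint intervals $[p,p+L_k)$ with $p\in U_k$. No change occurs in one of them.\hfill$\diamond$

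\medskip
For $H\subseteq Q_k$, consider the subsets of ${\cal H}_{k+1}$ having no common good pair in $H$. Let $\nu_k(H)$ be the minimum of their cardinalities and of $m_k+1$. This is a submeasure, and $\nu_k(Q_k)>m_k$ by the claim. If $\nu_k(H)>1$, then each $h\in{\cal H}_{k+1}$ has a good pair in $H$.

We now define the points at which the solution is tested. Let $A_0:=\{0\}$ and $A_{N+1}:=A_N+U_N$, so that $A_N\subseteq[0,L_N)$. For $p\in U_{\geq k}$, we set
$$x_k(p):=\bigcup_{N\geq k}\Big(A_N-\sum_{k\leq j<N}p_j\Big),$$
viewed as a subset of the first axis of $\Z^d$. The union is increasing. Its $N$-th term lies in $(-L_N,L_N)$, and the points added later have absolute value greater than $2L_N$. So $x_k$ is continuous, and $x_k(p)$ is nonempty with arbitrarily long gaps, which implies that $x_k(p)\in F_d$. Moreover $x_k(p)=p_k\cdot x_{k+1}(p_{>k})$.

For $(z,q)\in\Omega_{\geq k}$, we set $p_j:=q_j(z_j)$ and
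$$g_k(z,q):=\big(\hat s_k(x_k(p)),\hat h_k(x_k(p))\big)\in V_k.$$
These maps are $\bD\xi$-measurable, so Lemma \ref{canon} gives $\bD\xi$-measurable maps $g_k^*=(s_k,h_k)$. Let us check that $(s_k)$ solves the tail problem.

Fix $z\in 2^\omega$, and let $K_j$ be the corresponding sets. For each $k$, choose $q_k\in K_k$ good for $h_{k+1}(z_{>k})$. Put $p_k:=q_k(z_k)$ and $x_k:=x_k(p_{\geq k})$. Then $\hat s_k(x_k)=s_k(z_{\geq k})$ and $\hat h_k(x_k)=h_k(z_{\geq k})$ for all $k$. In particular, $p_k$ is $z_k$-good for $\hat h_{k+1}(x_{k+1})$. On $[0,L_{k+1})$, this last function differs from $i\mapsto\theta(i\cdot x_{k+1})$ by a constant in $4^{r_k}\ell_k\Z_2$. Therefore
$$\mu_k(\theta(x_k)[n_k])=z_k\quad\mbox{ and }\quad\theta(i\cdot x_k)[n_k]=\theta(x_k)[n_k]\ \mbox{ for }0\leq i<L_k.$$
We apply the second equality to $k+1$ and $i=p_k$. With (2), it gives $\hat s_{k+1}(x_k)=\hat s_{k+1}(x_{k+1})$. Now (3) at the point $x_k$ says that $\big(s_k(z_{\geq k}),z_k,s_{k+1}(z_{>k})\big)\in R_k$.
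\end{proof}

We can now prove the theorem. The problem with no constraint has class $1$, and the example has class $2$. If $3\leq\xi<\delta^1_2$, we apply the main lemma to the tail problem of Lemma \ref{tail}, and impose $Y^*$ on each coset of $\Z^2$ in $\Z^d$. The resulting problem has a $\bD\xi$-measurable solution on every free space by (a), and its class is $\xi$ by (b).

Conversely, suppose that a local problem has a Borel solution on $F_d$. The tuples of Borel codes for the fibers of a solution form a nonempty $\Pi^1_1$ set. By the basis theorem (see 4E in [Mo]), this set has a $\Delta^1_2$ element. The Kleene-Brouwer orderings of the trees underlying these codes are $\Delta^1_2$ well-orderings, so the class is less than $\delta^1_2$. This finishes the proof.

\head{Remarks.}
The last argument also applies to the free part of $(2^\omega)^{\Z^d}$, into which every free space maps continuously and equivariantly. So every problem with a Borel solution on all free spaces is in $\mathtt{BAIRE}_\alpha(\Z^d)$ for some $\alpha<\delta^1_2$.

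A $q$-toast is a family of finite subsets of the orbits, pairwise nested or disjoint, with boundaries $q$ apart, which exhausts each orbit. A toast algorithm works on any $q$-toast, for some $q$, and computes the label of a point from a piece containing it and the pieces inside that one. Borel $q$-toasts exist on $F_d$ for every $q$ (see [G-J-K-S2]), and by the basis theorem a sequence of them has a $\Delta^1_2$ code. Hence the classes of the problems solved by toast algorithms are bounded below $\delta^1_2$. By the theorem, some Borel solvable problem has no toast algorithm, which answers the question in [G-R2].

\section{References}

\noindent [A-S]\ \ N. Aubrun and M. Sablik, Simulation of effective subshifts by two-dimensional subshifts of finite type, {\it Acta Appl. Math.} 126 (2013), 35-63

\noindent [B-B-L-W]\ \ K. Berlow, A. Bernshteyn, C. Lyons and F. Weilacher, Separating complexity classes of LCL problems on grids, arXiv:2501.17445

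\noindent [Be]\ \ A. Bernshteyn, Probabilistic constructions in continuous combinatorics and a bridge to distributed algorithms, {\it Adv. Math.} 415 (2023), 108895

\noindent [D-L-T]\ \ C. A. Di Prisco, J. Llopis and S. Todor\v cevi\'c, Borel partitions of products of finite sets and the Ackermann function, {\it J. Combin. Theory Ser. A} 93 (2001), 333-349

\noindent [D-R-S]\ \ B. Durand, A. Romashchenko and A. Shen, Fixed-point tile sets and their applications, {\it J. Comput. System Sci.} 78 (2012), 731-764

\noindent [Ga-S]\ \ S. Gangloff and M. Sablik, Quantified block gluing for multidimensional subshifts of finite type: aperiodicity and entropy, {\it J. Anal. Math.} 144 (2021), 21-118

\noindent [G-J]\ \ S. Gao and S. Jackson, Countable abelian group actions and hyperfinite equivalence relations, {\it Invent. Math.} 201 (2015), 309-383

\noindent [G-J-K-S1]\ \ S. Gao, S. Jackson, E. Krohne and B. Seward, Continuous combinatorics of abelian group actions, arXiv:1803.03872

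\noindent [G-J-K-S2]\ \ S. Gao, S. Jackson, E. Krohne and B. Seward, Borel combinatorics of abelian group actions, arXiv:2401.13866

\noindent [G-R1]\ \ J. Greb\'\i k and V. Rozho\v n, Classification of local problems on paths from the perspective of descriptive combinatorics, arXiv:2103.14112

\noindent [G-R2]\ \ J. Greb\'\i k and V. Rozho\v n, Local problems on grids from the perspective of distributed algorithms, finitary factors, and descriptive combinatorics, arXiv:2103.08394

\noindent [K]\ \ A. S. Kechris, {\it Classical descriptive set theory}, Springer-Verlag, 1995

\noindent [K-S-T]\ \ A. S. Kechris, S. Solecki and S. Todor\v cevi\'c, Borel chromatic numbers, {\it Adv. Math.} 141 (1999), 1-44

\noindent [L-Z1]\ \ D. Lecomte and M. Zelen\'y, Descriptive complexity of countable unions of Borel rectangles, {\it Topology Appl.} 166 (2014), 66-84

\noindent [L-Z2]\ \ D. Lecomte and M. Zelen\'y, Borel chromatic number of closed graphs, {\it Fund. Math.} 234 (2016), 163-169

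\noindent [M]\ \ T. M\'atrai, On the closure of Baire classes under transfinite convergences, {\it Fund. Math.} 183 (2004), 157-168

\noindent [Mo]\ \ Y. N. Moschovakis, {\it Descriptive set theory}, second edition, Amer. Math. Soc., 2009

\noindent [R]\ \ R. M. Robinson, Undecidability and nonperiodicity for tilings of the plane, {\it Invent. Math.} 12 (1971), 177-209

\noindent [S-Z]\ \ S. Shelah and J. Zapletal, Ramsey theorems for product of finite sets with submeasures, {\it Combinatorica} 31 (2011), 225-244

\noindent [Sl]\ \ K. Slutsky, Katok's special representation theorem for multidimensional Borel flows, {\it Ergodic Theory Dynam. Systems} 44 (2024)

\noindent [T-V]\ \ S. Todor\v cevi\'c and Z. Vidny\'anszky, A complexity problem for Borel graphs, {\it Invent. Math.} 226 (2021), 225-249

\noindent [W]\ \ F. Weilacher, LCLs in the Borel hierarchy, arXiv:2601.19046

\end{document}
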